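\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\qed}{\hbox{\rule[-2pt]{3pt}{6pt}}}
\newcommand{\wt}{\operatorname{wt}}
\newtheorem{dfe}{Definition}[section]
\newtheorem{lem}[dfe]{Lemma}
\newtheorem{theo}[dfe]{Theorem}
\newtheorem{pro}[dfe]{Proposition}
\numberwithin{equation}{section}

\title{On $s$-distance sets in $\mathbb R^n$ with $\binom{n+s}{s}$ points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $s$-distance set in $\mathbb R^n$ has at most $\binom{n+s}{s}$ points. We prove that the only sets attaining this bound are the regular simplices, the arithmetic progressions on a line, and Lison\v ek's set of $45$ points in $\mathbb R^8$. It follows that the largest two-distance set in $\mathbb R^{22}$ has $275$ points.
\end{abstract}

\section{Introduction}

Bannai--Bannai--Stanton \cite{B-B-S} and Blokhuis \cite{Bl} proved in 1983 that
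\begin{equation}\label{equ:bound}
|X|\leq \binom{n+s}{s}
\end{equation}
for every $s$-distance set $X\subset\mathbb R^n$, that is, for every finite set in which exactly $s$ nonzero distances occur. Another proof was given by Petrov--Pohoata \cite{P-P}. Let $g(n,s)$ be the largest size of such a set. The following is known about the sharpness of (\ref{equ:bound}).\\
(i) Equality holds for $s=1$ and for $n=1$.\\
(ii) Lison\v ek \cite{Li} completed the determination of $g(n,2)$ for $n\leq 8$. He found that equality holds for the two-distance set
$$
L=\{e_i+e_j\mid 1\leq i<j\leq 9\}\cup\{\tfrac13\boldsymbol 1-e_i\mid 1\leq i\leq 9\},
$$
which lies in a hyperplane of $\mathbb R^9$. Here $\boldsymbol 1=e_1+\cdots+e_9$.\\
(iii) A tight spherical $4$-design in $\mathbb R^n$ is a two-distance set with $\binom{n+2}{2}-1$ points. Such designs exist for $n=2,6,22$ (see \cite{D-G-S}).\\
(iv) Two-distance sets built like $L$ were studied by Nozaki--Shinohara \cite{N-S} and by Bannai--Bannai--Lee--Xiang--Yu \cite{B-B-L-X-Y}. The second paper characterizes $L$ among the embeddings of coherent configurations of type $(2,2;3)$. Bounds that depend on the ratio of the two distances are given in \cite{C-Y}.\\
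(v) For $s\geq 3$ and $n\geq 2$, the value $g(n,s)$ is known for a few small pairs (see \cite{E-F,S-O}). For fixed $s$ the bound is asymptotically sharp, as the $0,1$-vectors of weight $s$ show.\\

On the sphere, a set attaining the corresponding bound is a tight design \cite{D-G-S}, and this is the basis of the nonexistence theorems there. Euclidean space has no invariant probability measure, so that argument is not available. To our knowledge it has been open, even for $s=2$, whether (\ref{equ:bound}) is attained in any case other than (i) and (ii). We settle this for all $n$ and $s$.

\begin{theo}\label{theo:main1}
Let $X$ be an $s$-distance set in $\mathbb R^n$ with $|X|=\binom{n+s}{s}$. Then $s=1$, or $n=1$, or $(n,s)=(8,2)$.
\end{theo}

\begin{theo}\label{theo:main2}
\begin{enumerate}
\item A set attaining the bound (\ref{equ:bound}) is a regular simplex, an arithmetic progression in $\mathbb R$, or a set similar to $L$.
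\item If $n\neq 1,8$, then $g(n,2)\leq n(n+3)/2$, with equality whenever $\mathbb R^n$ contains a tight spherical $4$-design. In particular $g(22,2)=275$.
\end{enumerate}
\end{theo}

The proof resembles a device of Bannai--Bannai \cite{B-B}, who treat antipodal spherical designs whose strength is one less than the theory of \cite{D-G-S} requires. They evaluate a product of kernels in two ways, after splitting off the terms that are known in advance, and this lowers by one the degree that is needed. Our set $X$ has no strength to begin with. We construct an indefinite substitute for the integral over the sphere, and split off $X$ itself as the known part. What remains behaves like a tight design whose degree is lower by one, and a kernel can be evaluated on it in two ways. The comparison gives an equation for the distances and allows the splitting to be repeated. For $s\geq 3$ and $n\geq 2$, the first two equations contradict each other.

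Three ideas come from earlier work. Polynomials on a Lorentzian space were applied to few-distance sets in \cite{B-B-D-S,Bl}. The commuting operators in Lemma \ref{lem:start} are those of the flat extension theorem for moment matrices \cite{C-F,L-M}. The integrality argument for $s=2$ is that of Larman--Rogers--Seidel \cite{L-R-S}.

The functionals and their kernels are introduced in \S 2. Theorem \ref{theo:main1} is proved in \S 3, and Theorem \ref{theo:main2} in \S 4.

\section{Some basic facts about kernels on paraboloids}

Let $R=\mathbb R[x_1,\ldots,x_n,r]$. Let $R_k$ be the space of polynomials of degree at most $k$, and let $P_k\subset R_k$ consist of those not involving $r$. Then
$$
p_k:=\binom{n+k}{k}=\dim P_k=\dim R_k-\dim R_{k-1}.
$$
We regard the elements of $R\otimes R$ as polynomials in two points $y=(x,r)$ and $y'=(x',r')$. Put
$$
\rho=|x|^2+2r,\qquad \rho'=|x'|^2+2r',\qquad
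z=x\cdot x'+r+r'=\tfrac12(\rho+\rho'-|x-x'|^2).
$$
Note that $z=\rho$ when $y'=y$. For $\lambda\in\mathbb R$, let $\Sigma_\lambda$ be the paraboloid $\rho=\lambda$. We identify it with $\mathbb R^n$ through $x$, so that $f|_{\Sigma_\lambda}$ is a polynomial in $x$ for each $f\in R$.

Give each $x_i$ the weight $1$ and give $r$ the weight $2$. We write $\wt f$ for the largest weight of a monomial in $f$, and we use the total weight on $R\otimes R$. Clearly $\deg f\leq\wt f$. Let $w=\wt f$, and call the part $f_w$ of weight $w$ the leading form of $f$. Then $f|_{\Sigma_\lambda}$ has degree at most $w$. Its part of degree $w$ is $f_w|_{\Sigma_0}$, which vanishes only if $\rho$ divides $f_w$.

Equip $\mathbb R^{n+2}$, with coordinates $(x,r,t)$, with the Lorentzian form
$$
\langle (x,r,t),(x',r',t')\rangle=x\cdot x'+rt'+tr'.
$$
Its Laplacian is $\Delta=\Delta_x+2\partial_r\partial_t$. We identify $y=(x,r)$ with $(x,r,1)$, and $R_m$ with the forms of degree $m$ on $\mathbb R^{n+2}$. Thus $\rho=\langle y,y\rangle$ and $z=\langle y,y'\rangle$. The Euclidean group acts linearly on $\mathbb R^{n+2}$. An orthogonal map acts on $x$, and the translation by $c$ acts as
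$$
(x,r,t)\mapsto(x+tc,\ r-c\cdot x-\tfrac12t|c|^2,\ t).
$$
This action preserves the form and $t$, and it is the usual action on each $\Sigma_\lambda$.

For $0\leq j\leq k$ let $\Lambda_j=\Delta^{k-j}\partial_r^{2j}/(2k)!$, a linear functional on $R_{2k}$. If $\xi\in\mathbb R^{n+2}$ has last coordinate $u$ and $G=\langle\xi,\xi\rangle$, then
\begin{equation}\label{equ:symbol}
\Lambda_j(\langle\xi,\cdot\rangle^{2k})=G^{k-j}u^{2j}.
\end{equation}
Hence $\Lambda_j$ is invariant under the Euclidean group. By its definition, it vanishes on every monomial whose weight differs from $2k+2j$.

\begin{dfe}
A functional $\Gamma=\sum_{j=0}^k\mu_j\Lambda_j$ on $R_{2k}$ with $\mu_0\neq0$ is called admissible of order $k$. Its parameters are $\kappa=2^{-k}\binom{2k}{k}/\mu_0$ and the numbers $a$ (for $k\geq1$) and $b$ (for $k\geq2$) defined by
$$
\sum_{j=0}^k\mu_jG^{k-j}u^{2j}\equiv
\mu_0\Bigl((G+au^2)^k+\frac{k(k-1)}{3}\,b\,G^{k-2}u^4\Bigr)\pmod{u^6}.
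$$
\end{dfe}

If we use $r-c/2$ as a coordinate in place of $r$, then $G$ is replaced by $G-cu^2$ in this expression. So $\rho$, $\rho'$, $z$ and $a$ are all lowered by $c$, while $\kappa$ and $b$ do not change. In this way we may always arrange that $a=0$.

\begin{pro}\label{pro:kernel}
Let $\Gamma$ be admissible of order $k$, and put $M=n+2k$.
\begin{enumerate}
\item $\Gamma(f)=0$ if $\wt f<2k$. The form $\Gamma(fg)$ is nondegenerate on $R_k$. Hence there is a unique $K\in R_k\otimes R_k$, called the kernel of $\Gamma$, with $\Gamma(K(y,\cdot)f)=f(y)$ for all $f\in R_k$. It is symmetric.
\item On $\Sigma_\lambda\times\Sigma_{\lambda'}$ the kernel is a polynomial of degree $k$ in $z$, namely
$$
K=\kappa\Bigl\{(z-a)^k-\binom k2\Bigl(\frac{(\lambda-a)(\lambda'-a)}{M}+b\Bigr)(z-a)^{k-2}+\cdots\Bigr\},
$$
where the omitted terms have degree at most $k-3$.
\item Every polynomial of degree $k$ in $z$ is the restriction to $\Sigma_0\times\Sigma_0$ of the kernel of some admissible functional of order $k$.
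\item Let $k\geq1$, $\lambda\in\mathbb R$ and $l=\lambda-a$. The functional $f\mapsto\Gamma((\rho-\lambda)f)$, denoted by $(\rho-\lambda)\Gamma$, is admissible of order $k-1$. Its parameters, whenever they are defined, are
$$
\kappa_1=\frac{k\kappa}{M},\qquad a_1=a-\frac{2l}{M},\qquad
b_1=\frac{M+4}{M}\,b-\frac{6l^2}{M^2}.
$$
\end{enumerate}
\end{pro}
{\bf Proof}
The first assertion of (1) holds for each $\Lambda_j$. After a complex change of coordinates, (\ref{equ:symbol}) shows that $\Lambda_0$ is a nonzero multiple of the integral over $S^{n+1}$. So $\Lambda_0(fg)$ is nondegenerate on $R_k$. By the addition formula \cite{D-G-S}, the kernel $K^{(0)}$ of $\mu_0\Lambda_0$ is a multiple of the homogenization of $Q_k+Q_{k-2}+\cdots$, where the $Q_i$ are the Gegenbauer polynomials of $S^{n+1}$. This sum is the classical Gegenbauer polynomial $C_k^{(n/2+1)}$. Therefore, for some $\kappa_0\neq0$,
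\begin{equation}\label{equ:K0}
K^{(0)}=\kappa_0\Bigl\{z^k-\binom k2\frac{\rho\rho'}{M}z^{k-2}+\cdots\Bigr\},
\end{equation}
where the omitted terms are multiples of $(\rho\rho')^iz^{k-2i}$ with $i\geq2$.

Let $B_j$ be the matrix of $\Lambda_j(fg)$ in the monomial basis of $R_k$. The operator $B_0^{-1}B_j$ lowers weights by $2j$. Hence $\sum_j\mu_jB_j$ is inverted by a finite geometric series, which proves (1). Collecting the terms of this series by weight, we obtain $K=\sum_{j=0}^kK^{(j)}$, where $K^{(j)}$ is homogeneous of weight $2k-2j$ and invariant under the Euclidean group. For $j\geq 1$, $\mu_0K^{(j)}$ is a polynomial in $\mu_1/\mu_0,\ldots,\mu_j/\mu_0$, and the only term of $K^{(j)}$ that involves $\mu_j$ is
\begin{equation}\label{equ:linear}
-\mu_j\Lambda_j\bigl(K^{(0)}(y,\cdot)K^{(0)}(y',\cdot)\bigr).
\end{equation}
An invariant polynomial in $x,x'$ is a polynomial in $|x-x'|^2$. So on $\Sigma_\lambda\times\Sigma_{\lambda'}$ the term $K^{(j)}$ is a polynomial in $z$ of degree at most $k-j$, and its coefficient of $z^{k-j}$ does not depend on $\lambda,\lambda'$.

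Let $y,y'\in\Sigma_0$. Then $K^{(0)}(y,\cdot)=\kappa_0\langle y,\cdot\rangle^k$. Put $\xi=\alpha y+\beta y'$ in (\ref{equ:symbol}), so that $G=2\alpha\beta z$ and $u=\alpha+\beta$. The coefficient of $\alpha^k\beta^k$ gives
$$
\binom{2k}{k}\Lambda_j\bigl(\langle y,\cdot\rangle^k\langle y',\cdot\rangle^k\bigr)=\binom{2j}{j}(2z)^{k-j}.
$$
For $j=0$, this and the reproducing property show that $\kappa_0=\kappa$. For $j\geq1$, it shows that on $\Sigma_0\times\Sigma_0$ the term (\ref{equ:linear}) equals
$$
-\kappa\,\frac{\mu_j}{\mu_0}\,2^{-j}\binom{2j}{j}z^{k-j}.
$$
Thus the coefficients of $z^k,z^{k-1},\ldots,1$ can be prescribed by choosing $\mu_0,\mu_1,\ldots,\mu_k$ in turn. This proves (3).

For (2) and (4) we may assume $a=0$. Then $\mu_1=0$ and $\mu_2/\mu_0=k(k-1)b/3$. So $K^{(1)}=0$, and $K^{(2)}$ contributes $-\kappa\binom k2b$ to the coefficient of $z^{k-2}$. Together with (\ref{equ:K0}) this proves (2).

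Finally, differentiating with respect to $\xi$, we have
$$
2k(2k-1)\,\Gamma\bigl((\rho-l)\langle\xi,\cdot\rangle^{2k-2}\bigr)
=(\Delta-l\partial_r^2)\sum_j\mu_jG^{k-j}u^{2j}.
$$
Here $\Delta(G^iu^{2j})=2i(n+2i+4j)G^{i-1}u^{2j}$ and $\partial_r^2(G^iu^{2j})=4i(i-1)G^{i-2}u^{2j+2}$. Modulo $u^6$, the right side is therefore
$$
2kM\mu_0\Bigl\{G^{k-1}-(k-1)\frac{2l}{M}G^{k-2}u^2+\frac{(k-1)(k-2)}{3}\,\frac{M+4}{M}\,b\,G^{k-3}u^4\Bigr\}.
$$
Reading off the parameters gives (4).
\hfill\qed

\begin{lem}\label{lem:H}
Let $k\geq2$, let $\Gamma_1$ be admissible of order $k-1$, and put
$$
H=\{f\in R_k\mid \Gamma_1(fg)=0\ \mbox{for all}\ g\in R_{k-2}\}.
$$
For every $\lambda$ we have $R_k=H\oplus(\rho-\lambda)R_{k-2}$. A nonzero $f\in H$ has a nonzero restriction to $\Sigma_\lambda$, of degree $\wt f$. The same holds for the restriction of a nonzero element of $H\otimes H$ to $\Sigma_\lambda\times\Sigma_\lambda$.
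\end{lem}
{\bf Proof}
By Proposition \ref{pro:kernel} (1) and (4), the form given by $(\rho-\lambda)\Gamma_1$ is nondegenerate on $R_{k-2}$. This yields the direct sum.

Let $f\in H$ have leading form $f_w\neq0$, and let $\Lambda_0$ be taken in order $k-1$. Then $\Lambda_0(f_wg)=0$ for every monomial $g\in R_{k-2}$. Indeed, this is automatic unless $w+\wt g=2k-2$, and in that case $\Lambda_0(f_wg)$ is a multiple of $\Gamma_1(fg)=0$. The form given by $\rho\Lambda_0$ is nondegenerate on $R_{k-2}$, so $f_w$ is not divisible by $\rho$. Hence $f|_{\Sigma_\lambda}$ has degree $w$.

Choose a basis $\{f_i\}$ of $H$ with linearly independent leading forms. By what we have just proved, these forms remain independent on $\Sigma_0$. Expanding in the basis $\{f_i\otimes f_j\}$ gives the last assertion.
\hfill\qed

\section{Proof of Theorem 1.1}

The following definition describes what is left of an admissible functional when a set attaining (\ref{equ:bound}) has been split off. The remainder need not consist of real points, so we work with an algebra in place of a set.

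\begin{dfe}\label{dfe:triple}
Let $\Gamma$ be admissible of order $k\geq1$ with kernel $K$. Let $\lambda\in\mathbb R$, and let $K_1$ be the kernel of $\Gamma_1=(\rho-\lambda)\Gamma$. Let $A$ be a quotient algebra of $R$. We call $(\Gamma,\lambda,A)$ a residual triple of order $k$ if the following hold.
\begin{enumerate}
\item[(a)] The natural map $R_{k-1}\to A$ is bijective.
\item[(b)] There is a linear functional $\tau$ on $A$ with $\tau(f)=\Gamma_1(f)$ for all $f\in R_{2k-2}$.
\item[(c)] $K=(z-\lambda)K_1$ in $A\otimes A$.
\end{enumerate}
\end{dfe}

Assume (a) and (b). Then $\tau(fg)$ is nondegenerate on $A$, so we may identify $A\otimes A$ with the linear operators on $A$, letting $f\otimes g$ act by $h\mapsto\tau(gh)f$. The kernel $K_1$ acts as the identity. Consequently, for every $\Psi\in R\otimes R$,
\begin{equation}\label{equ:diag}
\Psi K_1\ \mbox{acts on $A$ as multiplication by}\ \Psi(y,y).
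\end{equation}
In particular, (c) says that $K$ acts as multiplication by $\rho-\lambda$.

Now let $s\geq2$, and let $X$ be an $s$-distance set with $|X|=p_s$ and squared distances $d_1<\cdots<d_s$. We place $X$ in $\Sigma_0$. By Proposition \ref{pro:kernel} (3) there is an admissible $\Gamma$ of order $s$ with
\begin{equation}\label{equ:F}
K=\prod_{i=1}^s\Bigl(1+\frac{2z}{d_i}\Bigr)=\prod_{i=1}^s\Bigl(1-\frac{|x-x'|^2}{d_i}\Bigr)
\qquad\mbox{on}\ \Sigma_0\times\Sigma_0.
\end{equation}
By Proposition \ref{pro:kernel} (2), its parameter $a$ satisfies
\begin{equation}\label{equ:l}
-a=\frac{d_1+\cdots+d_s}{2s}>0.
\end{equation}
For $v\in X$ put $K_v=K(v,\cdot)\in R_s$.

\begin{lem}\label{lem:start}
There is a residual triple $(\Gamma,0,A)$ of order $s$ such that $K_v=0$ in $A$ for all $v\in X$.
\end{lem}
{\bf Proof}
By (\ref{equ:F}) we have $\Gamma(K_vK_{v'})=K(v,v')=\delta_{v,v'}$. So the $K_v$ span a space $W$ of dimension $p_s$, on which $\Gamma(fg)$ is positive definite. Define
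$$
\sigma(f)=\Gamma(f)-\sum_{v\in X}f(v)\qquad(f\in R_{2s}).
$$
Each $K_v$ lies in the radical of the form $\sigma(fg)$ on $R_s$. Conversely, an element $f$ of the radical equals $\sum_vf(v)K_v$. Thus the radical is $W$.

We claim that $R_s=R_{s-1}\oplus W$. Let $H$ be the space of Lemma \ref{lem:H} for $\Gamma_1=\rho\Gamma$. Since $\rho$ vanishes on $X$, we have $W\subset H$. The space $H\cap R_{s-1}$ is the orthogonal complement of $R_{s-2}$ in $R_{s-1}$ with respect to $\Gamma_1$, so it has dimension $p_{s-1}$. By Lemma \ref{lem:H}, each element of $P_{s-1}$ is the restriction to $\Sigma_0$ of an element of $H$ of weight at most $s-1$. These elements lie in $R_{s-1}$, and by dimension they fill $H\cap R_{s-1}$. Hence any $f\in W\cap R_{s-1}$ has weight at most $s-1$. Then $\Gamma(f^2)=0$, so $f=0$. As $\dim W=p_s$, the claim follows.

For $\ell\in\{x_1,\ldots,x_n,r\}$ and $f\in R_{s-1}$, let $T_\ell f$ be the projection of $\ell f$ to $R_{s-1}$ along $W$. For $f,g\in R_{s-1}$ we have
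$$
\sigma(T_\ell f\cdot g)=\sigma(\ell fg),\qquad
\sigma(T_\ell f\cdot T_{\ell'}g)=\sigma(\ell\ell'fg).
$$
The form $\sigma(fg)$ is nondegenerate on $R_{s-1}$, so the $T_\ell$ are self-adjoint and commute. Let $A$ be the quotient of $R$ by the ideal $\{f\mid f(T)1=0\}$. For $f\in R_s$, the vector $f(T)1$ is the projection of $f$ along $W$. Hence (a) holds and $W$ vanishes in $A$.

The functional $\tilde\sigma(f)=\sigma(f(T)1)$ is defined on $A$. For $f,g\in R_s$,
$$
\tilde\sigma(fg)=\sigma(f(T)1\cdot g(T)1)=\sigma(fg).
$$
So $\tilde\sigma=\sigma$ on $R_{2s}$. Since $\rho$ vanishes on $X$, the functional $\tau(f)=\tilde\sigma(\rho f)$ satisfies (b).

Finally, let $h\in A$, and let $f\in R_{s-1}$ represent $\rho h$. Then
$$
\tau(K(y,\cdot)h)=\sigma(K(y,\cdot)f)=f(y)-\sum_{v\in X}f(v)K_v(y),
$$
and the right side equals $\rho h$ in $A$. This proves (c).
\hfill\qed\\

The next lemma is the main step. It turns relation (c), which holds only in $A\otimes A$, into a three-term recurrence between polynomials.

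\begin{lem}\label{lem:key}
Let $(\Gamma,\lambda,A)$ be a residual triple of order $k\geq2$. Put
$$
l=\lambda-a,\qquad \lambda_1=a+\frac{k-2}{n+k}\,l,
$$
and let $K_2$ be the kernel of $\Gamma_2=(\rho-\lambda_1)\Gamma_1$. Define
$$
\Omega=K-(z-\lambda)K_1,\qquad
\Theta=(z-\lambda_1)K_1-(\rho-\lambda_1)(\rho'-\lambda_1)K_2.
$$
Then $k\Omega=(n+k)\Theta$ in $R\otimes R$.
\end{lem}
{\bf Proof}
We may assume $a=0$. Put $\Phi=k\Omega-(n+k)\Theta$ and $\Sigma=\Sigma_{\lambda_1}$, and let $H$ be the space of Lemma \ref{lem:H}.

Let $g\in R_{k-2}$. Multiply each of the four terms of $\Omega$ and $\Theta$ by $g(y')$, and apply $\Gamma_1$ in the variable $y'$. By the reproducing properties, both terms of $\Omega$ give $(\rho-\lambda)g$, and both terms of $\Theta$ give $(\rho-\lambda_1)g$. As $\Phi$ is symmetric, it follows that $\Phi\in H\otimes H$.

With $M=n+2k$ and $a_1=-2l/M$ we have $k\lambda+(n+k)\lambda_1=-(k-1)Ma_1$. Therefore
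\begin{equation}\label{equ:Phi}
\Phi=kK-M\bigl(z+(k-1)a_1\bigr)K_1\qquad\mbox{on}\ \Sigma\times\Sigma.
\end{equation}
By Proposition \ref{pro:kernel} (2) and (4), this is a polynomial in $z$ in which the coefficients of $z^k$ and $z^{k-1}$ vanish. Suppose that $\Phi\neq0$. By Lemma \ref{lem:H}, the polynomial (\ref{equ:Phi}) is nonzero, say of degree $m\leq k-2$, and $\wt\Phi=2m$.

We next construct a linear map $\pi:A\to P_{k-1}$ such that
\begin{equation}\label{equ:pi}
\pi\bigl((\rho-\lambda_1)R_{k-2}\bigr)=0,\qquad
\pi(f)=f|_\Sigma\quad\mbox{if}\ \wt f\leq k-1.
\end{equation}
It suffices to check that these two requirements are compatible. Suppose that $\wt f\leq k-1$, that $g\in R_{k-2}$, and that $h=f-(\rho-\lambda_1)g$ vanishes in $A$. By (b) we have $h\in H$. Since $h|_\Sigma=f|_\Sigma$ has degree at most $k-1$, Lemma \ref{lem:H} gives $h\in R_{k-1}$. By (a) we get $h=0$, and so $f|_\Sigma=0$. Thus $\pi$ exists. Note that $\deg\pi(f)\leq\wt f$ for every $f\in R$, because $\pi$ takes its values in $P_{k-1}$.

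Put $\Psi=(x_1-x_1')\Phi$. We evaluate $(\pi\otimes\pi)\Psi$ in two ways. By (c) and (\ref{equ:diag}),
$$
\Psi=(n+k)(x_1-x_1')(\rho-\lambda_1)(\rho'-\lambda_1)K_2\qquad\mbox{in}\ A\otimes A.
$$
In the term with $x_1$ the second tensor factor lies in $(\rho-\lambda_1)R_{k-2}$, and in the term with $x_1'$ the first factor does. Hence $(\pi\otimes\pi)\Psi=0$.

On the other hand, $\Psi$ is a combination of monomials $f\otimes g$ with $\wt f+\wt g\leq 2m+1$. Consider the coefficient of $x_1^{m+1}(x_1')^m$ in $(\pi\otimes\pi)\Psi$ and in $\Psi|_{\Sigma\times\Sigma}$. In both cases only the monomials with $\wt f=m+1$ and $\wt g=m$ contribute. Since $m+1\leq k-1$, the two coefficients are equal by (\ref{equ:pi}). The highest part of $\Psi|_{\Sigma\times\Sigma}$ is a nonzero multiple of $(x_1-x_1')|x-x'|^{2m}$, in which this coefficient is $(-1)^m\binom{2m+1}{m}\neq0$. This contradiction shows that $\Phi=0$.
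\hfill\qed

\begin{lem}\label{lem:step}
In the situation of Lemma \ref{lem:key}, the following hold.
\begin{enumerate}
\item $\displaystyle b=\frac{6n+k(4-n)}{(n+4)(n+k)(n+2k)}\,l^2$.
\item Let $A_1=A/\{h\mid(\rho-\lambda_1)h=0\}$. Then $(\Gamma_1,\lambda_1,A_1)$ is a residual triple of order $k-1$.
\end{enumerate}
\end{lem}
{\bf Proof}
Again let $a=0$ and $M=n+2k$. Put
\begin{equation}\label{equ:l1}
l_1=\lambda_1-a_1=\frac{k(M-2)}{M(n+k)}\,l.
\end{equation}
We have $(z+(k-1)a_1)(z-a_1)^{k-1}=z^k-\binom k2a_1^2z^{k-2}+\cdots$. The coefficient of $z^{k-2}$ in (\ref{equ:Phi}) is zero, so Proposition \ref{pro:kernel} (2) gives
$$
k\Bigl(\frac{\lambda_1^2}{M}+b\Bigr)=ka_1^2+(k-2)\Bigl(\frac{l_1^2}{M-2}+b_1\Bigr),
$$
where the last term is absent for $k=2$. Substituting the values of $a_1$, $b_1$, $\lambda_1$ and $l_1$, we obtain
$$
\frac{2(n+4)}{M}\,b=\frac{l^2}{M^2}\Bigl(12-2k+\frac{2k(k-2)}{n+k}\Bigr).
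$$
This is (1).

By (c) and Lemma \ref{lem:key}, $\Theta=0$ in $A\otimes A$. By (\ref{equ:diag}), multiplication by $\rho-\lambda_1$ therefore has its image in $(\rho-\lambda_1)R_{k-2}$. So $R_{k-2}\to A_1$ is surjective. The functional $\tau_1(f)=\tau((\rho-\lambda_1)f)$ is defined on $A_1$ and agrees with $\Gamma_2$ on $R_{2k-4}$. Since $\Gamma_2(fg)$ is nondegenerate on $R_{k-2}$, the map $R_{k-2}\to A_1$ is also injective. This gives (a) and (b) for the new triple. Finally, $\tau_1(K_1(y,\cdot)h)=\tau(K_1(y,\cdot)(\rho-\lambda_1)h)$ equals $(\rho-\lambda_1)h$ in $A$, and hence in $A_1$. This gives (c).
\hfill\qed\\

We can now prove Theorem \ref{theo:main1}. Assume $n\geq2$ and $s\geq2$, and take the triple of Lemma \ref{lem:start}. Put $M=n+2s$. By (\ref{equ:l}) we have $l=-a>0$.\\

\noindent
{\bf The case $s\geq3$.}
Lemma \ref{lem:step} (1) and Proposition \ref{pro:kernel} (4) give
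$$
b_1=\frac{M+4}{M}\,b-\frac{6l^2}{M^2}=\frac{s(4-n)(M-2)}{(n+4)(n+s)M^2}\,l^2.
$$
The triple $(\Gamma_1,\lambda_1,A_1)$ has order $s-1\geq2$, so Lemma \ref{lem:step} (1) applies to it as well. With (\ref{equ:l1}) it gives
$$
b_1=\frac{6n+(s-1)(4-n)}{(n+4)(n+s-1)(M-2)}\cdot\frac{s^2(M-2)^2}{M^2(n+s)^2}\,l^2.
$$
Equating the two values, we find
\begin{align*}
0&=(4-n)(n+s)(n+s-1)-s\bigl(6n+(s-1)(4-n)\bigr)\\
&=n(1-n)(n+2s-4).
\end{align*}
This is impossible for $n\geq2$.\\

\noindent
{\bf The case $s=2$.}
Here $M=n+4$, and Lemma \ref{lem:step} (1) gives $b=4l^2/M^2$. By (\ref{equ:F}) and Proposition \ref{pro:kernel} (2), the numbers $-d_1/2$ and $-d_2/2$ are the roots of
$$
(z+l)^2=\frac{l^2}{M}+b=\frac{n+8}{(n+4)^2}\,l^2.
$$
So $\gamma=(d_1+d_2)/(d_2-d_1)$ satisfies
$$
\gamma^2=\frac{(n+4)^2}{n+8}=n+\frac{16}{n+8}.
$$
Consider the matrix indexed by $X$ with entries $(d_1+d_2-2|x-x'|^2)/(d_2-d_1)$. Its diagonal entries are $\gamma$, its other entries are $\pm1$, and its rank is at most $n+2<|X|$. Thus $-\gamma$ is an eigenvalue of an integer matrix, and the rational number $\gamma^2$ is an integer. Hence $n+8$ divides $16$, that is, $n=8$. Theorem \ref{theo:main1} is proved.
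\hfill\qed

\section{Proof of Theorem 1.2}

\noindent
{\bf Proof of Theorem 1.2 (1)}\\
If $s=1$, then $X$ is a regular simplex. Let $n=1$, and let the points be $v_0<\cdots<v_s$. The $s$ distances are the numbers $v_i-v_0$ with $i\geq 1$. The numbers $v_i-v_1$ with $i\geq2$ are $s-1$ distances smaller than $v_s-v_0$. Hence $v_i-v_1=v_{i-1}-v_0$ for all $i\geq 1$, and $X$ is an arithmetic progression.

By Theorem \ref{theo:main1}, it remains to treat $(n,s)=(8,2)$. Scale $X$ so that $l=6$, and shift $r$ so that $a=0$. In the notation of \S 3 we then have
$$
X\subset\Sigma_6,\qquad b=1,\qquad \lambda_1=0,\qquad K_1=\kappa_1(z+1),\qquad K_2=\kappa_1/10.
$$
The algebra $A$ has dimension $10$. The algebra $A_1$ has dimension $1$, so $A\to A_1$ is the evaluation at a real point $y_0$. Condition (c) for $(\Gamma_1,0,A_1)$ reads $10(\rho(y_0)+1)=\rho(y_0)$. Thus $\rho(y_0)=-10/9$ and $K_1(y_0,y_0)=-\kappa_1/9$. Put
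$$
B=\{h\in A\mid \rho h=0\}=\{h\in A\mid h(y_0)=0\}.
$$
We have $\rho h=h(y_0)\rho$ for all $h\in A$. So $\varepsilon=\rho/\rho(y_0)$ is an idempotent, and $B=(1-\varepsilon)A$ is an algebra with unit.

The form $\kappa_1\tau(fg)$ on $A\cong R_1$ is inverse to $z+1$, so it has signature $(9,1)$. The vector $K_1(y_0,\cdot)$ has negative norm, and its orthogonal complement is $B$. Hence the form is positive definite on $B$. The multiplication operators of $B$ commute and are self-adjoint, so $B\cong\mathbb R^9$ as an algebra. Its nine characters are the evaluations at distinct real points $y_1,\ldots,y_9$. These points lie in $\Sigma_0$, because $\rho B=0$.

By (\ref{equ:diag}), $(x_m-x_m')K_1=0$ in $A\otimes A$ for every $m$. So $K_1(y_i,y_j)=0$ for $1\leq i<j\leq9$. This says that the $y_i$, as points of $\mathbb R^8$, form a regular simplex with squared edge length $2$. For $v\in X$, Lemma \ref{lem:start} gives $K(v,y_i)=0$. On $\Sigma_6\times\Sigma_0$ we have $K=\kappa(z^2-1)$ and $2z=6-|x-x'|^2$. Hence the squared distance in $\mathbb R^8$ from $v$ to each $y_i$ is $4$ or $8$.

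Identify $\mathbb R^8$ with the hyperplane of $\mathbb R^9$ on which the coordinates have sum $1$, in such a way that $y_i=e_i$. For $v\in X$ put $c=(|v|^2-7)/2$. Every coordinate of $v$ is $c$ or $c+2$. If $j$ of them equal $c+2$, then
$$
9c+2j=1,\qquad 9c^2+4cj+4j=2c+7.
$$
Eliminating $c$ gives $(j-2)(j-8)=0$. Therefore $v$ is one of the $36$ points $2(e_i+e_{i'})-\frac13\boldsymbol 1$ or one of the $9$ points $\frac13\boldsymbol 1-2e_i$. Since $|X|=45$, all of these occur. The similarity $v\mapsto\frac12(v+\frac13\boldsymbol 1)$ carries $X$ onto $L$.\\

\noindent
{\bf Proof of Theorem 1.2 (2)}\\
The inequality follows from (\ref{equ:bound}) and Theorem \ref{theo:main1}. By \cite{D-G-S}, a tight spherical $4$-design is a two-distance set with $n(n+3)/2$ points, and one exists for $n=22$.
\hfill\qed

\section{Concluding Remarks}

The lemmas of \S 3 also hold for $n=1$, where the extremal sets are known, and this gives a check on the computation. By Proposition \ref{pro:kernel} (2) and Lemma \ref{lem:step} (1), the variance of $d_1,\ldots,d_s$, divided by the square of their mean, is
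$$
\frac{(s-1)(n^2+10n+8s)}{(n+4)(n+s)(n+2s)}.
$$
For $n=1$ this is $(s-1)(8s+11)/(5(s+1)(2s+1))$, which is the correct value for $d_i=i^2$.\\

A set is called isosceles if any three of its points determine at most two distances. Blokhuis \cite{Bl} proved that an isosceles set in $\mathbb R^n$ has at most $\binom{n+2}{2}$ points. He also proved that a set attaining this bound is either a two-distance set or a spherical two-distance set together with its centre. In the second case the spherical set has $n(n+3)/2$ points, so it is a tight $4$-design \cite{D-G-S}. Theorem \ref{theo:main2} thus shows that, for $n\geq2$, the isosceles sets attaining the bound are exactly the sets similar to $L$ and the tight spherical $4$-designs with their centres added.\\

Our argument uses the equality $|X|=p_s$ in Lemma \ref{lem:start}, and so it lowers the bound (\ref{equ:bound}) by only one. For $s=2$ this is best possible in dimensions $2$, $6$ and $22$. We do not know whether a two-distance set with $n(n+3)/2$ points must be spherical when $n$ is large, or how far (\ref{equ:bound}) can be lowered for $s\geq3$.

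\noindent
2020 Mathematics Subject Classification.

Primary: 52C10, Secondary: 05B30, 05E30.\\

\noindent
Key words and phrases.

$s$-distance set, two-distance set, tight design, reproducing kernel

\end{document}
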